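\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\CP{\mathbb{CP}}
\newcommand\Iscr{\mathscr I}
\newcommand\Oscr{\mathscr O}
\newcommand\Cscr{\mathscr C}
\newcommand\F{\mathcal F}
\newcommand\di{\partial}
\newcommand\wh{\widehat}
\newcommand\dist{\mathrm{dist}}

\begin{document}

\title[Equidimensional immersions of Stein manifolds]{Equidimensional immersions of Stein manifolds into projective and affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that holomorphic immersions of a Stein manifold of dimension $n\ge2$ into $\CP^n$ or $\C^n$ obey the parametric h-principle with approximation. The space of such immersions therefore has the weak homotopy type of the space of formal immersions, as was known for $n=1$. In particular, every parallelisable Stein manifold is a Riemann domain over $\C^n$, which answers a question of Gromov. The main step is a Runge theorem for locally biholomorphic maps.
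\end{abstract}

\maketitle

\section{The main result}

Let $M$ be a Stein manifold of dimension $n$, and let $Y$ be either $\CP^n$ or $\C^n$. We shall find the weak homotopy type of the space $\Iscr(M,Y)$ of holomorphic immersions $M\to Y$. As the dimensions agree, these are the locally biholomorphic maps.

A \emph{formal immersion} is a pair $(f,\lambda)$, where $f:M\to Y$ is continuous and $\lambda:TM\to f^*TY$ is an isomorphism of topological complex vector bundles. Such pairs form a space $\Iscr_{\rm formal}(M,Y)$. We give both spaces the compact-open topology and consider the map
\[
\Phi:\Iscr(M,Y)\longrightarrow\Iscr_{\rm formal}(M,Y),\qquad \Phi(f)=(f,df).
\]

\begin{theorem}\label{th:main}
Let $M$ be a Stein manifold of dimension $n\ge2$, and let $Y=\CP^n$ or $Y=\C^n$. Then $\Phi$ satisfies the parametric h-principle with approximation. In particular, it is a weak homotopy equivalence.
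\end{theorem}

The precise statement is Theorem \ref{th:PHP}, which also covers leafwise immersions of foliated Stein manifolds. For $n=1$, the weak homotopy equivalence was proved by Forstneri\v c \cite{F21} for $\CP^1$, and by Forstneri\v c and L\'arusson \cite{FL} for $\C$. It thus holds in every dimension.

\begin{corollary}\label{cor:existence}
Let $M$ be a Stein manifold of dimension $n$.
\begin{enumerate}[\rm(a)]
\item $M$ immerses holomorphically into $\C^n$ if and only if the complex vector bundle $TM$ is trivial.
\item $M$ immerses holomorphically into $\CP^n$ if and only if $TM\oplus\C$ is topologically isomorphic to $E^{\oplus(n+1)}$ for some complex line bundle $E$.
\item If $TM$ is trivial, then $\Iscr(M,\C^n)$ and $\Iscr(M,\CP^n)$ are weakly homotopy equivalent to the spaces of continuous maps $\Cscr(M,U(n))$ and $\Cscr(M,PU(n+1))$, respectively.
\end{enumerate}
\end{corollary}

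Part (a) is immediate. For (b), use the Euler sequence: a nowhere vanishing section $s$ of $E^{\oplus(n+1)}$ defines a map $f:M\to\CP^n$ with $f^*T\CP^n\cong E^{\oplus(n+1)}/\C s$, and every map arises in this way. For (c), note that a formal immersion is then a map into the frame bundle of $Y$, and that $PU(n+1)$ acts freely and transitively on the unitary frames of $\CP^n$.

\begin{corollary}\label{cor:Runge}
Let $K\subset\C^n$, $n\ge2$, be a compact polynomially convex set. A holomorphic immersion $f$ from a neighbourhood of $K$ to $\C^n$ is a uniform limit, on a neighbourhood of $K$, of immersions $\C^n\to\C^n$ if and only if $df:K\to GL_n(\C)$ is null-homotopic. This is always the case when $K$ is convex.
\end{corollary}

Indeed, the condition says that the germ of $(f,df)$ along $K$ extends to a formal immersion of $\C^n$, so Theorem \ref{th:PHP} applies. The same theorem, used for the foliation by the fibres of $u$, gives the following.

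\begin{corollary}\label{cor:completion}
Let $u:M\to\C^q$ be a holomorphic submersion, where $q\le n-2$. If $\ker du$ is trivial, there is a holomorphic map $f:M\to\C^{n-q}$ such that $(u,f)$ is an immersion.
\end{corollary}

\begin{example}
Every smooth closed complex hypersurface in $\C^{n+1}$ is parallelisable \cite{Forster}, and hence immerses into $\C^n$. Next, let $M=X\times\C^{n-1}$, where $X$ is a connected open Riemann surface with $H_1(X,\Z)=\Z^k$. Since $\pi_1(PU(n+1))=\Z/(n+1)\Z$, the space $\Iscr(M,\CP^n)$ has $(n+1)^k$ path components. For $n=1$ this is the count $2^k$ of \cite{F21}.
\end{example}

Let us compare these statements with earlier work. Gunning and Narasimhan \cite{GN} showed that every open Riemann surface immerses into $\C$. The basic h-principle for immersions $M^n\to\C^N$ with $N>n$ is due to Eliashberg and Gromov \cite{GE,Gromov}, and Kolari\v c \cite{Kolaric} gave a parametric form of it. Forstneri\v c \cite{F03} proved the basic h-principle for submersions $M^n\to\C^q$ with $q<n$. In equal dimensions $n\ge2$, immersions could be obtained after a homotopy of the Stein structure \cite{FS}.

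For the given complex structure, even existence has, to our knowledge, remained open in every dimension $n\ge2$. The question appears in \cite[p.~70]{Gromov}, as Problem 1 in \cite{F03}, and as Problem 9.13.3 in \cite{F17}, and it is recalled in \cite{F21}. Corollary \ref{cor:existence}(a) answers it. Corollary \ref{cor:Runge} answers Problem 2 in \cite{F03}, where it is pointed out that approximation on convex sets would settle Problem 1. We do not settle the case $q=n-1$ of Corollary \ref{cor:completion} (see \cite[Problem 3]{F03}), and we do not treat general Oka targets.

The new part of the proof is Section \ref{sec:C2}, which concerns holomorphic families of immersions into $\C^2$. An entire immersed curve in $\C^2$ extends to an entire immersion $\C^2\to\C^2$: sweep out the plane by lines transverse to the curve, and parametrise each line so as to miss its focal point. We patch many such maps along a comb. Higher dimensions then follow by changing two components at a time.

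Several tools and ideas are borrowed. We rely on Forstneri\v c's splitting lemma \cite{F03} and on Anders\'en--Lempert theory \cite{AL,FR,Kutz}. The parametrisation of the lines is the exponential device of Buzzard and Lu \cite{BL}. Attaching arcs and then filling in the discs between them is modelled on the work of Alarc\'on and Forstneri\v c on Oka-1 manifolds \cite{AF}. Lemma \ref{lem:curves} is in the spirit of removal of singularities \cite{GE}, and the passage from $\C^n$ to $\CP^n$ imitates Kusakabe's localisation argument \cite{Kusakabe}. The treatment of parameters and bumps follows \cite[Chapter 5]{F17} and \cite{HL}. Section \ref{sec:proof} adapts Gromov's sheaf-theoretic method \cite[Sect.~2.2]{Gromov}.

\section{Analytic preliminaries}\label{sec:prelim}

From now on, $Z$ is a Stein manifold with a nonsingular holomorphic foliation $\F$ whose leaves have dimension $n=\dim Y\ge2$. A \emph{leafwise immersion} is a holomorphic map $f$ to $Y$ such that $df|_{T\F}$ is invertible at every point. For compact $K\subset Z$, we write $\Iscr(K)$ for the set of leafwise immersions defined near $K$. We use the following conventions.
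\begin{enumerate}
\item Families and homotopies are continuous, and their members are defined on a common neighbourhood of the set in question.
\item A \emph{parameter pair} $(P,Q)$ consists of a compact polyhedron $P\subset\R^k\subset\C^k$ and a subpolyhedron $Q$. The manifold $\C^k\times Z$ is foliated by the sets $\{p\}\times(\text{leaf})$.
\item Approximation \emph{near} $K$ is uniform approximation on a neighbourhood which does not depend on the accuracy.
\end{enumerate}
A compact $\Oscr(Z)$-convex set has a basis of compact $\Oscr(Z)$-convex neighbourhoods. Hence our approximation results for pairs $K\subset L$ can always be applied to slightly larger sets. This gives approximation near $K$ by maps defined on a fixed neighbourhood of $L$.

We also need linear interpolation in $\CP^n$. A rank one projection $\pi$ of $\C^{n+1}$ determines the affine chart $\{[v]:\pi v\ne0\}$, which contains the image of $\pi$. By Cartan's Theorem B, a holomorphic map $f$ from a Stein manifold to $\CP^n$ is the image of a holomorphic field of such projections. Projections with a given image form an affine space. So, near a Stein compact, a partition of unity in the parameter provides such fields for a whole family of maps. Convex combinations in the corresponding charts join $f$ to every nearby holomorphic map. We call this the \emph{linear homotopy}. By the Cauchy estimates, it consists of leafwise immersions if $f$ is one and the maps are close enough.

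A \emph{Cartan pair} $(A,B)$ consists of compact sets such that $A\cup B$ and $C=A\cap B$ have bases of Stein neighbourhoods and $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. An \emph{$\F$-map} is a holomorphic map close to the identity which moves points within the plaques of $\F$. The following is \cite[Theorem 4.1]{F03}; see also \cite[Theorem 9.7.1]{F17}.

\begin{theorem}[Forstneri\v c]\label{th:split}
Let $(A,B)$ be a Cartan pair and $U$ a neighbourhood of $C$. There are neighbourhoods $A',B',C'$ of $A,B,C$ such that every $\F$-map $\gamma:U\to Z$ sufficiently close to the identity satisfies $\gamma\circ\alpha=\beta$ on $C'$ for some injective $\F$-maps $\alpha:A'\to Z$ and $\beta:B'\to Z$. These depend continuously on $\gamma$ and tend to the identity as $\gamma$ does.
\end{theorem}

\begin{lemma}\label{lem:glue}
Let $(A,B)$ be a Cartan pair and $h_p\in\Iscr(C)$ a family over a compact space. Suppose that $b_p\in\Iscr(B)$ is a family, defined on a fixed neighbourhood of $B$, which is sufficiently close to $h_p$ near $C$. Then
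\[
h_p\circ\alpha_p=b_p\circ\beta_p\quad\text{near }C
\]
for families of $\F$-maps $\alpha_p$ near $A$ and $\beta_p$ near $B$, which equal the identity whenever $b_p=h_p$. If $h_p\in\Iscr(A)$, the two sides define a family in $\Iscr(A\cup B)$ which is close to $h_p$ near $A$.
\end{lemma}

\begin{proof}
The inverse function theorem on plaques gives a unique $\F$-map $\gamma_p$ near $C$ with $h_p=b_p\circ\gamma_p$. Apply Theorem \ref{th:split}.
\end{proof}

Let $K\subset L$ be compact $\Oscr(Z)$-convex sets and $(P,Q)$ a parameter pair. Put
\[
P'=P\times[0,1],\qquad Q'=(P\times\{0\})\cup(Q\times[0,1]).
\]
A \emph{Runge problem} is a family $f_{p,s}\in\Iscr(K)$ over $P'$ whose restriction to $Q'$ is a family in $\Iscr(L)$. It is \emph{solvable} if it can be approximated near $K$ by families in $\Iscr(L)$ which agree with it over $Q'$. The next lemma turns the parameters into complex variables.

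\begin{lemma}\label{lem:hat}
Given a Runge problem, put $\wh K=(P'\times K)\cup(Q'\times L)$ and $\wh L=P'\times L$.
\begin{enumerate}[\rm(a)]
\item The sets $\wh K$ and $\wh L$ are $\Oscr(\C^{k+1}\times Z)$-convex.
\item The map $(p,s,x)\mapsto f_{p,s}(x)$ is a uniform limit on $\wh K$, together with its leafwise differential, of maps $\hat f\in\Iscr(\wh K)$. Each $\hat f$ is homotopic in $\Iscr(\wh K)$ to the map $(p,s,x)\mapsto\hat f(p,0,x)$, which belongs to $\Iscr(\wh L)$.
\item The problem is solvable if, after a slight enlargement of $K$ and $L$, these maps $\hat f$ are uniform limits on $\wh K$ of maps in $\Iscr(\wh L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Continuous functions on $P'$ are uniform limits of polynomials. Hence hulls of sets lying over $P'$ are formed fibrewise, which gives (a).

For vector-valued families, apply the Oka--Weil theorem at finitely many parameter values, on slightly larger fibres. Combine the results by a partition of unity on $P'$ whose members that meet $Q'$ are centred in $Q'$, and approximate the members of the partition by polynomials. For $\CP^n$, approximate a family of projections in this way and take the eigenline of the eigenvalue close to $1$. The homotopy in (b) is $\hat f(p,ts,x)$, $t\in[0,1]$; it is defined because $\wh K$ is invariant under $s\mapsto ts$.

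For (c), we obtain a family $F_q\in\Iscr(L)$, $q\in P'$, which is close to $f_q$ near $K$, and near $L$ when $q\in Q'$. Let $r$ be a retraction onto $Q'$ of a sufficiently small neighbourhood of $Q'$ in $P'$. On this neighbourhood $F_q$ is close to $f_{r(q)}$ near $L$. Interpolate linearly between them, using a cut-off function of $q$.
\end{proof}

\section{An approximation theorem for families of immersions into $\C^2$}\label{sec:C2}

In this section $Y=\C^2$ and $Z=\C^m\times\C^2$, with coordinates $(w,z)=(w,z_1,z_2)$ and leaves $w=\mathrm{const}$. Here $m\ge0$ is arbitrary. We write $z_1=x+iy$, $\zeta=(w,z_2)$ and $\di_j=\di/\di z_j$. We identify a map $f$ to $\C^2$ with the self-map $(w,f)$ of $Z$. Thus leafwise immersions can be composed, and the \emph{identity} is the map $z$. All automorphisms and vector fields preserve $w$.

Let $\Iscr_0(K)$ be the set of maps homotopic to the identity in $\Iscr(K)$. For a closed polydisc $\Pi$ we have $\Iscr_0(\Pi)=\Iscr(\Pi)$. Indeed, if $\Pi$ is centred at $0$, then $f$ is homotopic to $f-f(w,0)$, and the maps $t^{-1}(f(tw,tz)-f(tw,0))$ join the latter to an element of the connected group $GL_2(\C)$. It follows that the class $\Iscr_0$ is invariant under changes of coordinates by automorphisms.

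\begin{proposition}\label{prop:C2}
Let $K$ be a compact polynomially convex set in a closed polydisc $\Pi\subset Z$. Every $f\in\Iscr_0(K)$ is a uniform limit on $K$ of maps in $\Iscr(\Pi)$.
\end{proposition}

We use the Anders\'en--Lempert theorem in the following form \cite{AL,FR,Kutz}.

\smallskip
(AL) \emph{Let $H$ be a compact polynomially convex set and $\xi_s$, $s\in[0,1]$, a family of holomorphic vector fields near $H$. If the trajectories starting in an open set $U$ remain in $\mathring H$, then the time-one map is a locally uniform limit on $U$ of automorphisms.}
\smallskip

Nothing is required of the hulls of the images of $U$: the fields $\xi_s$ are limits on $H$ of polynomial fields, and these are finite sums of complete fields, namely shear and overshear fields on $\C^2$ multiplied by monomials in $w$.

A leafwise immersion on an open set is \emph{approximable} if it is a locally uniform limit of leafwise immersions $Z\to\C^2$. Compositions of approximable maps are approximable.

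\begin{lemma}\label{lem:Moser}
\begin{enumerate}[\rm(a)]
\item Let $H$ be compact and polynomially convex, and let $f_s\in\Iscr(H)$ be a smooth path with $f_0$ approximable on $\mathring H$. Put $\xi_s=-(\di_zf_s)^{-1}\di_sf_s$. If the trajectories of $\xi_s$ which lie in an open set $U$ at time $1$ stay in $\mathring H$ for $0\le s\le1$, then $f_1$ is approximable on $U$.
\item Let $f$ be approximable on a neighbourhood $V$ of a compact polynomially convex set $S$. There is a neighbourhood of $S$ on which every holomorphic map sufficiently close to $f$ on $V$ is approximable.
\end{enumerate}
\end{lemma}

\begin{proof}
The value of $f_s$ is constant along trajectories. Hence $f_1=f_0\circ\psi$, where $\psi$ is the flow from time $1$ to time $0$, and (a) follows from (AL). For (b), take a polynomially convex neighbourhood $H\subset V$ of $S$ and the linear homotopy. The field $\xi_s$ is then small.
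\end{proof}

\begin{lemma}\label{lem:curves}
If $K$ is compact and polynomially convex, every $f\in\Iscr_0(K)$ can be approximated near $K$ by polynomial maps $g:Z\to\C^2$ such that $\di_2g$ has no zeros on $Z$.
\end{lemma}

\begin{proof}
Call $g$ \emph{regular} if $\di_2g$ has no zeros. Fix pairwise independent linear forms $\ell_1,\ldots,\ell_4$ on $\C^2$ and nonzero vectors $e_i\in\ker\ell_i$. Put $J_i(g)=\ell_i(\di_2g)$. An \emph{$i$-move} with holomorphic coefficient $h$ is the operation
\[
g\longmapsto g+hJ_i(g)^2e_i.
\]
It leaves $J_i(g)$ unchanged, so it is reversible. It also leaves $\di_2g$ unchanged on $\{J_i(g)=0\}$, so it preserves regularity. It suffices to reach $f$ from the identity by finitely many moves with coefficients in $\Oscr(K)$, since we can then replace the coefficients by polynomials. As $f$ is joined to the identity through regular maps, we need only connect a regular map $g$ to every $\tilde g$ which is sufficiently close to it near $K$.

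Put $\tilde J_i=J_i(\tilde g)$ and $D=(\tilde J_1\tilde J_2)^2$. For $i=3,4$, the functions $J_i(g)^2$ and $(J_1(g)J_2(g))^2$ have no common zeros, so they generate the unit ideal of $\Oscr(K)$. Perturbing a fixed B\'ezout identity, we get
\[
1=A\,J_i(g^*)^2+B\,D
\]
for all $g^*$ and $\tilde g$ close to $g$, with $A,B$ uniformly bounded near $K$.

Write $\tilde g-g=h_3e_3+h_4e_4$. The $4$-move with coefficient $Ah_4$ reduces the $e_4$-component of the difference to $Bh_4D$. A $3$-move then does the same for the other component. We arrive at a map $g_1$ with
\[
\tilde g-g_1=D(v_1e_1+v_2e_2),
\]
where $v_1,v_2$ are small. The map $g_2=\tilde g-Dv_1e_1$ arises from $\tilde g$ by a $1$-move. Moreover, $J_2(g_2)=\tilde J_2-\ell_2(e_1)\di_2(Dv_1)$ is the product of $\tilde J_2$ and a function close to $1$. Hence $g_2-g_1=Dv_2e_2$ is a multiple of $J_2(g_2)^2e_2$, and $g_1$ arises from $g_2$ by a $2$-move.
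\end{proof}

The next lemma is a local model. Put $\eta=10^{-3}$, and for $R>0$ consider the U-shaped arc
\[
\Gamma=[-1,R]\ \cup\ [-1,-1+2\pi i]\ \cup\ \big([-1,R]+2\pi i\big)\subset\C.
\]
It matters that $\eta$ does not depend on $R$.

\begin{lemma}\label{lem:model}
Let $a$ be an entire function of $\zeta$, and let $\Delta\subset\C^{m+1}$ be a closed polydisc. The map $(t,\zeta)\mapsto(a(\zeta)t+e^t,z_2)$ is approximable near the polynomially convex set
\begin{equation}\label{eq:S}
S=\big\{(t,\zeta)\in\Gamma\times\Delta:\ |a(\zeta)-1|\le\eta|e^{t/2}|\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the closed $\frac12$-neighbourhood of $\Gamma$, a topological disc. Let $\Delta'$ be a closed polydisc containing $\Delta$ in its interior, and put
\[
H=\big\{(t,\zeta)\in\Gamma'\times\Delta':\ |(a(\zeta)-1)e^{-t/2}|\le2\eta\big\}.
\]
Both $H$ and $S$ are polynomially convex. At each point of $\Gamma'$, either $|e^t|\le e^{-1/2}$ or $|\arg e^t|\le\frac12$. Hence $|1+e^t|\ge\frac15(1+|e^t|)$ on $\Gamma'$. Approximating $\log(1+e^t)$ on $\Gamma'$ by polynomials, exponentiating and integrating, we see that $f_0=(t+e^t,z_2)$ is approximable on $\mathring H$.

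Put $a_s=1+s(a-1)$ and $f_s=(a_st+e^t,z_2)$. On $H$ we have $|a_s+e^t|\ge\frac16(1+|e^t|)$, so $f_s\in\Iscr(H)$. The field in Lemma \ref{lem:Moser}(a) is
\[
\xi_s=-\frac{(a-1)\,t}{a_s+e^t}\,\frac{\di}{\di t}.
\]
On $H$ it satisfies
\[
|\xi_s|\le12\eta\,(|\Re t|+7)\,e^{-|\Re t|/2}\le84\eta<\tfrac1{10}.
\]
Along a trajectory, $\zeta$ is constant and $t$ moves by less than $\frac1{10}$. Trajectories which end near $S$ therefore stay in $\mathring H$, and Lemma \ref{lem:Moser}(a) applies.
\end{proof}

We can now extend an immersion across a real hyperplane.

\begin{lemma}\label{lem:halfspace}
Let $L\subset Z$ be compact and polynomially convex, and put $L_c=L\cap\{x\le c\}$. Every $f\in\Iscr_0(L_0)$ is a uniform limit on $L_0$ of maps in $\Iscr_0(L)$.
\end{lemma}

\begin{proof}
In Steps 1--4 we approximate $f$ by maps in $\Iscr(L)$. Since $f\in\Iscr_0(L_c)$ for small $c>0$, a translation shows that it suffices to approximate on $L_{-\epsilon}$ for a given $\epsilon>0$.

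\smallskip\noindent
\emph{Step 1: entire immersions along the slices.}
Let $g$ be an approximation of $f$ given by Lemma \ref{lem:curves}. The Jacobian of $f$ is homotopic to $1$ through nonvanishing functions, so it has a holomorphic logarithm near $L_0$. Hence there is a polynomial $u$ such that the entire function $a=e^{-u}\det(\di_1g,\di_2g)$ satisfies
\begin{equation}\label{eq:a}
|a-1|<\eta/2\quad\text{on }L_0.
\end{equation}
Since $\di_2g$ has no zeros, there is an entire map $\nu:Z\to\C^2$ with $\det(\nu,\di_2g)=e^u$. Then $\di_1g=a\nu+b\,\di_2g$ for an entire function $b$.

Put $\kappa=e^{-u}\det(\nu,\di_2\nu)$. For $c\in\C$, define
\[
F_c(t,\zeta)=g+\tau\nu,\qquad \tau=\frac{e^{\kappa t}-1}{\kappa},
\]
where $g,\nu,\kappa,u$ are evaluated at $(c,\zeta)$. This map is entire in $(c,t,\zeta)$, and
\begin{equation}\label{eq:sweep}
\det(\di_tF_c,\di_2F_c)=e^{\kappa t}\det(\nu,\di_2g+\tau\di_2\nu)=e^{\kappa t}e^u(1+\kappa\tau)=e^{u+2\kappa t}.
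\end{equation}
Thus $F_c$ is a leafwise immersion on all of $Z$. At $t=0$ it has value $g$ and partial derivatives $\nu$ and $\di_2g$.

\smallskip\noindent
\emph{Step 2: a corrugation.}
Choose $r>0$ and a closed polydisc $\Delta$ with $L\subset\{|z_1|<r\}\times\Delta$. Let $I=i[-r-1,r+1]$, and fix $R>0$ such that
\begin{equation}\label{eq:R}
|a-1|\le\eta e^{R/2}\quad\text{on }I\times\Delta.
\end{equation}
For $c\in I$, let $S_c$ be the set \eqref{eq:S} associated with the function $a(c,\cdot)$. For small $\delta>0$ put
\[
g_\delta=g+\delta e^{z_1/\delta}\nu,\qquad
G_{c,\delta}(t,\zeta)=g(c+\delta t,\zeta)+\delta e^t\nu(c+\delta t,\zeta).
\]
On $L_0$, the map $g_\delta$ differs from $g$ by $O(\delta)$, and its Jacobian equals $e^u(a+e^{z_1/\delta})+O(\delta)$. By \eqref{eq:a}, we have $g_\delta\in\Iscr(L_{-\delta})$ for small $\delta$.

Uniformly for $c\in I$ and for $(t,\zeta)$ in any compact set,
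\[
G_{c,\delta}(t,\zeta)=g+\delta\big((at+e^t)\nu+bt\,\di_2g\big)+O(\delta^2),
\]
with coefficients evaluated at $(c,\zeta)$. Inverting $F_c$ locally at $(0,\zeta)$, we obtain on such a set
\[
G_{c,\delta}=F_c\circ D_\delta\circ\psi_{c,\delta},\qquad
\psi_{c,\delta}(t,\zeta)=(a(c,\zeta)t+e^t,z_2)+O(\delta),
\]
where $D_\delta(t,\zeta)=(\delta t,\zeta)$.

Let $c_*\in I$. By Lemmas \ref{lem:model} and \ref{lem:Moser}(b), there is a neighbourhood of $S_{c_*}$ on which $\psi_{c,\delta}$ is approximable for all $c$ near $c_*$ and all small $\delta$. This neighbourhood contains $S_c$ for $c$ near $c_*$. By compactness of $I$ and \eqref{eq:sweep}, the following holds for all small $\delta$: for every $c\in I$, the map $G_{c,\delta}$ is approximable near $S_c$.

At the points $c_j=2\pi i\delta j$, $j\in\Z$, we have $G_{c_j,\delta}(t,\zeta)=g_\delta(c_j+\delta t,\zeta)$. So, whenever $c_j\in I$, the map $g_\delta$ is approximable near
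\[
S^j=\{(c_j+\delta t,\zeta):(t,\zeta)\in S_{c_j}\}.
\]

\smallskip\noindent
\emph{Step 3: a comb.}
Let $N$ be the least integer with $2\pi\delta N\ge r$. We take $\delta<\epsilon$ so small that $(R+1)\delta<r$ and $c_j\in I$ for $|j|\le N$. For $-N\le j<N$, let $\Gamma_j$ be the union of the left, lower and upper sides of the rectangle
\[
E_j=\{-\delta\le x\le r,\ \ 2\pi\delta j\le y\le2\pi\delta(j+1)\}.
\]
Consider the comb
\[
\Lambda=\{-r\le x\le-\delta,\ |y|\le2\pi\delta N\}\cup\bigcup_j\Gamma_j
\]
and the map $\phi_0(x+iy)=\min\{x,R\delta\}+iy$, which takes $\Gamma_j$ onto $c_j+\delta\Gamma$.

We claim that, for small $\delta$, the map $(\phi_0(z_1),\zeta)$ takes $L\cap\{z_1\in\Gamma_j\}$ into $S^j$ for every $j$. At points with $x\ge R\delta$ this follows from \eqref{eq:R}. At the other points, $(c_j,\zeta)$ lies within $O(\delta)$ of $L_{R\delta}$, and these sets shrink to $L_0$ as $\delta\to0$. Hence \eqref{eq:a} gives $|a(c_j,\zeta)-1|<\eta e^{-1/2}$, which proves the claim. We now fix $\delta$.

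The map $\phi_0$ is a uniform limit on $\Lambda$ of entire functions without critical points. To see this, let $k$ be large, and take a continuous function $v\le0$ on $\Lambda$ which equals $0$ for $x\le R\delta$ and $-k$ for $x\ge R\delta+1/k$. Approximate $v$ by a polynomial $\tilde v$, using Mergelyan's theorem, and put $\phi(z_1)=-\delta+\int_{-\delta}^{z_1}e^{\tilde v}$.

The map $(\phi(z_1),\zeta)$ is a leafwise immersion on $Z$. If $\phi$ is close enough to $\phi_0$, it follows that
\[
h(z_1,\zeta)=g_\delta(\phi(z_1),\zeta)
\]
is a leafwise immersion near $L\cap\{z_1\in\Lambda\}$, is approximable near each set $L\cap\{z_1\in\Gamma_j\}$, and is close to $f$ on $L_{-\epsilon}$.

\smallskip\noindent
\emph{Step 4: filling in the gaps.}
For small $\mu>0$, put
\begin{align*}
A&=L\cap\{\dist(z_1,\Lambda)\le2\mu\},\\
B_j&=L\cap\{z_1\in E_j,\ \dist(z_1,\Gamma_j)\ge\mu\}.
\end{align*}
The sets $B_j$ are pairwise disjoint, and $(A,\bigcup_jB_j)$ is a Cartan pair with union $L$. If $\mu$ is small enough, then $h\in\Iscr(A)$, and $h$ is approximable near each $A\cap B_j$. For each $j$, choose a leafwise immersion $Z\to\C^2$ close to $h$ near $A\cap B_j$, and restrict it to a fixed small neighbourhood of $B_j$. Lemma \ref{lem:glue} gives a map in $\Iscr(L)$ which is close to $h$ on $A$, and hence to $f$ on $L_{-\epsilon}$.

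\smallskip\noindent
\emph{Step 5: the homotopy class.}
Let $f_s\in\Iscr(L_0)$ be a path from the identity to $f$, and let $\Pi\supset L$ be a closed polydisc. The set
\[
L^*=([0,1]\times L)\cup(\{0\}\times\Pi)\subset\C^{m+1}\times\C^2
\]
is polynomially convex. Apply Lemma \ref{lem:hat}(b) to the pair $L_0\subset\Pi\cap\{x\le0\}$, with $P$ a point and $Q=\varnothing$. It approximates the path by a map $\hat f\in\Iscr(L^*_0)$. We have $\hat f\in\Iscr_0(L^*_0)$, because $\hat f(0,\cdot)$ is close to the identity together with its leafwise differential. By Steps 1--4, with $m+1$ in place of $m$, we can approximate $\hat f$ by some $F\in\Iscr(L^*)$. Then $F(1,\cdot)$ is close to $f$ on $L_0$, and it is homotopic in $\Iscr(L)$ to $F(0,\cdot)\in\Iscr(\Pi)=\Iscr_0(\Pi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C2}]
We first show that for each $q\notin K$ there is an automorphism $\Psi$ with $x\circ\Psi<0$ on $K$ and $x(\Psi(q))>0$. After a translation, $x<0$ on $K$. The slice of $K$ in the leaf through $q$ is polynomially convex, so its complement in that leaf is connected. Join $q$ in this complement to a point with $x>0$ by a polygonal path, and let $K'$ be a polynomially convex neighbourhood of $K$ missing the path. After subdivision, each edge lies in the interior of a closed ball $B$, disjoint from $K'$, such that $K'\cup B$ is polynomially convex. Apply (AL) to the field which vanishes near $K'$ and equals the edge vector near $B$. The composition of the resulting automorphisms is the required $\Psi$.

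By compactness, there are automorphisms $\Psi_1,\ldots,\Psi_k$ such that the polynomially convex sets
\[
K^i=\Pi\cap\{x\circ\Psi_l\le0\ \text{for all}\ l>i\},\qquad 0\le i\le k,
\]
contain $K$, and $K^0$ is so close to $K$ that $f\in\Iscr_0(K^0)$. We have $K^k=\Pi$ and $K^{i-1}=K^i\cap\{x\circ\Psi_i\le0\}$. Apply Lemma \ref{lem:halfspace} in the coordinates $\Psi_i$, successively for $i=1,\ldots,k$.
\end{proof}

\section{Parametric Runge theorem for leafwise immersions}\label{sec:Runge}

We return to the general setting of Section \ref{sec:prelim}.

\begin{theorem}\label{th:Runge}
Let $K\subset L$ be compact $\Oscr(Z)$-convex sets.
\begin{enumerate}[\rm(a)]
\item If $f_s\in\Iscr(K)$, $s\in[0,1]$, is a path with $f_0\in\Iscr(L)$, then $f_1$ can be approximated near $K$ by maps in $\Iscr(L)$.
\item Every Runge problem for $K\subset L$ is solvable.
\end{enumerate}
\end{theorem}

We shall pass from $K$ to $L$ by attaching small bumps.

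\begin{lemma}\label{lem:bumps}
Let $K\subset L$ be as above, let $U$ be an open neighbourhood of $K$, and let $\mathcal U$ be an open cover of $L\setminus K$. There are compact $\Oscr(Z)$-convex sets $A_i$ and $B_i$ such that
\[
K\subset A_0\subset U,\qquad A_{i+1}=A_i\cup B_i,\qquad A_k=L,
\]
each $(A_i,B_i)$ is a Cartan pair, and each $B_i$ lies in a member of $\mathcal U$.
\end{lemma}

\begin{proof}
Choose a smooth strictly plurisubharmonic function $\rho$ on $Z$ which is negative on $K$ and positive off $U$. Choose smooth functions $\chi_1,\ldots,\chi_d\ge0$ with sum $1$ on $L\cap\{\rho\ge0\}$, such that $\chi_j$ is supported in the interior of a compact $\Oscr(Z)$-convex set $N_j$ lying in a member of $\mathcal U$. For small $\epsilon>0$, all the functions $\rho-\epsilon(\chi_1+\cdots+\chi_j)$ are plurisubharmonic. Hence the sets
\[
A_{l,j}=L\cap\{\rho\le\epsilon(l+\chi_1+\cdots+\chi_j)\},\qquad l\ge0,\ \ 0\le j\le d,
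\]
are $\Oscr(Z)$-convex. We have $A_{l,d}=A_{l+1,0}$, and $A_{l,0}=L$ for large $l$. Finally, $A_{l,j}$ is the union of $A_{l,j-1}$ and $A_{l,j}\cap N_j$. These two sets form a Cartan pair because $\operatorname{supp}\chi_j\subset\mathring N_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Runge}]
By Lemma \ref{lem:hat}, if (a) holds for a given target $Y$ and all $(Z,\F)$, then so does (b). We prove (a) in three cases.

\smallskip\noindent
\emph{Case 1: $Y=\C^2$.}
Cover $L$ by open sets which are mapped biholomorphically onto polydiscs by $(w,f_0)$, where $w$ is a system of local first integrals of $\F$. Apply Lemma \ref{lem:bumps}, with $U$ so small that $f_s\in\Iscr(A_0)$.

Suppose that we have a path $f_s\in\Iscr(A_i)$ starting at $f_0$. In the chart containing $B_i$, the sets $C_i=A_i\cap B_i$ and $B_i$ are polynomially convex, and $f_0$ is the identity. So the maps $\hat f$ which Lemma \ref{lem:hat} associates with the Runge problem $(f_s)$ for $C_i\subset B_i$ belong to $\Iscr_0(\wh K)$. By Proposition \ref{prop:C2} and Lemma \ref{lem:hat}(c), this problem is solvable. Lemma \ref{lem:glue} then gives a path in $\Iscr(A_{i+1})$ which starts at $f_0$ and approximates $f_s$ near $A_i$. After finitely many steps we reach $L$.

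\smallskip\noindent
\emph{A reduction for the remaining cases.}
Enlarging $L$, we may assume that $K\subset\mathring L$. Call $f\in\Iscr(K)$ \emph{good} if it can be approximated near $K$ by maps in $\Iscr(L)$.

For $Y=\C^n$, let $\theta_1^t,\ldots,\theta_d^t$ be the groups of translations in the coordinate directions. For $Y=\CP^n$, take finitely many groups of transvections
\[
\theta^t[v]=[v+t\ell(v)e],\qquad \ell(e)=0,
\]
whose generators span $\mathfrak{sl}_{n+1}(\C)$. In both cases the generators span every tangent space of $Y$. For a holomorphic function $h$, write $(\theta^hf)(x)=\theta^{h(x)}(f(x))$. It suffices to prove the following for each of our groups $\theta$.

\smallskip
$(*)$ \emph{If $f$ is good, $h\in\Oscr(K)$, and $\theta^{sh}f\in\Iscr(K)$ for all $s\in[0,1]$, then $\theta^hf$ is good.}
\smallskip

Indeed, given $f\in\Iscr(K)$, the map $t\mapsto\theta_1^{t_1}\cdots\theta_d^{t_d}(f(x))$ is a submersion at $t=0$. The kernel of its differential has a holomorphic complement near $K$. By the inverse function theorem, every $\tilde f$ close to $f$ near $K$ equals $\theta_1^{h_1}\cdots\theta_d^{h_d}f$ for small $h_j\in\Oscr(K)$. So $(*)$, applied forwards and backwards along this chain, shows that $f$ is good if and only if $\tilde f$ is. Goodness is therefore constant along paths, and (a) follows.

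In proving $(*)$, we enlarge $K$ slightly and replace $f$ and $h$ by close approximations. We may thus assume that $f\in\Iscr(L)$ and $h\in\Oscr(Z)$, and we need only approximate $\theta^hf$ uniformly on $K$. Replacing $Z$ by a Stein neighbourhood of $L$, we may also assume that $f$ is a leafwise immersion on $Z$.

\smallskip\noindent
\emph{Case 2: $Y=\C^n$, $n\ge3$.}
We may suppose that $\theta$ translates the last coordinate. Write $f=(u,f_{n-1},f_n)$, where $u$ has $n-2$ components. The bundle $T\F\cap\ker du$ is tangent to a nonsingular foliation $\F'$ with two-dimensional leaves. A map $(u,g)$ is a leafwise immersion for $\F$ precisely when $g$ is one for $\F'$. Case 1, applied to $\F'$ and the path $(f_{n-1},f_n+sh)$, proves $(*)$.

\smallskip\noindent
\emph{Case 3: $Y=\CP^n$.}
Let $\theta^t[v]=[v+t\ell(v)e]$, and identify $\{\ell\ne0\}\subset\CP^n$ with $\C^n$. The maps $f_s=\theta^{sh}f$ are holomorphic on $Z$. They all have the same preimage $H$ of the hyperplane $\{\ell=0\}$. The generator of $\theta$ vanishes on this hyperplane, so at a point $x\in H$ we have $df_s=d\theta^{sh(x)}\circ df$. Consequently,
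\[
f_s\in\Iscr(K^*),\qquad\text{where }K^*=K\cup(H\cap L).
\]
The set $K^*$ is $\Oscr(Z)$-convex. Indeed, a point $q\in L\setminus K^*$ is separated from it by $\varphi\psi^j$ for large $j$, where $\varphi,\psi\in\Oscr(Z)$ satisfy $\varphi|_H=0$ and $\varphi(q)=\psi(q)=1>\max_K|\psi|$.

Apply Lemma \ref{lem:bumps} to $K^*\subset L$, with $\mathcal U=\{Z\setminus H\}$ and with $U$ so small that $f_s\in\Iscr(A_0)$. Put $\Sigma=\bigcup_iB_i$. Then $f(\Sigma)\subset\C^n$, and the condition
\begin{equation}\label{eq:affine}
f_s(A_i\cap\Sigma)\subset\C^n\quad\text{for all }s\in[0,1]
\end{equation}
holds for $i=0$. Suppose that we have a path $f_s\in\Iscr(A_i)$ which starts at $f$ and satisfies \eqref{eq:affine}. It is a Runge problem for $A_i\cap B_i\subset B_i$ with target $\C^n$, which is solvable by the previous cases. Lemma \ref{lem:glue} gives a path in $\Iscr(A_{i+1})$ which starts at $f$, approximates $f_s$ near $A_i$, and maps $B_i$ into $\C^n$. If the approximation is close enough, the new path satisfies \eqref{eq:affine} with $i+1$ in place of $i$. Finitely many such steps prove $(*)$.
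\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

A \emph{formal leafwise immersion} is a pair $(f,\lambda)$, where $f$ is a continuous map to $Y$ and $\lambda:T\F\to f^*TY$ is a continuous complex vector bundle isomorphism. It is \emph{holonomic} if $f$ is holomorphic and $\lambda=df|_{T\F}$, in which case we identify it with $f$.

\begin{theorem}[The parametric h-principle with approximation]\label{th:PHP}
Let $Z$ be a Stein manifold with a nonsingular holomorphic foliation whose leaves have dimension $n\ge2$, and let $Y=\CP^n$ or $Y=\C^n$. Let $K\subset Z$ be compact and $\Oscr(Z)$-convex, and let $(P,Q)$ be a pair of compact polyhedra. Suppose that $\sigma_p$, $p\in P$, is a family of formal leafwise immersions on $Z$ which is holonomic near $K$, and which is holonomic on $Z$ for $p\in Q$.

Then there is a homotopy $\sigma_p^t$, $t\in[0,1]$, fixed for $p\in Q$, such that $\sigma^0_p=\sigma_p$ and $\sigma^1_p$ is holonomic on $Z$ for all $p\in P$. Near $K$, the homotopy can be chosen holonomic and as close as desired to $\sigma_p$.
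\end{theorem}

Theorem \ref{th:main} is the case where $Z=M$ is foliated by its connected components. The weak homotopy equivalence follows by taking for $(P,Q)$ a ball of any dimension and its boundary.

We begin with compact sets. All homotopies below are fixed for $p\in Q$, and $*$ denotes concatenation. Let $\sigma=(\sigma_p)$ be a family of formal leafwise immersions near a compact set $C$, holonomic for $p\in Q$. A \emph{solution over $C$} is a homotopy near $C$ from $\sigma$ to a holonomic family. Call $C$ \emph{soft} if solutions exist for all $(P,Q)$ and all such $\sigma$.

Solutions over a soft set are unique in the following sense.

\smallskip
(U) \emph{If $\tau$ and $\tau'$ are solutions over $C$, ending at $f$ and $f'$, then there is a holonomic homotopy $h$ from $f$ to $f'$ near $C$ such that $\tau*h$ is homotopic to $\tau'$ with fixed ends.}
\smallskip

To see this, apply softness to the reverse of $\tau$ followed by $\tau'$. The parameter space is $P\times[0,1]$, and the fixed subspace is $(P\times\{0,1\})\cup(Q\times[0,1])$.

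\begin{lemma}\label{lem:soft}
Every compact $\Oscr(Z)$-convex set is soft.
\end{lemma}

\begin{proof}
Let $\iota:Z\to\C^N=\R^{2N}$ be a proper holomorphic embedding. A \emph{box} is a product $T$ of $2N$ compact intervals, some of which may be points. The set $Z_T=\iota^{-1}(T)$ is compact and $\Oscr(Z)$-convex. Given a compact $\Oscr(Z)$-convex set $C$ and a neighbourhood $U$ of it, we can arrange that $C\subset Z_T\subset U$ by adding finitely many components to $\iota$. So it suffices to prove that every $Z_T$ is soft. We use induction on $\dim T$.

If $\dim T=0$, then $Z_T$ is empty or a single point $x$. Choose foliated coordinates $(w,z)$ at $x$. Choose an affine chart on $Y$ which contains the value of $\sigma_p$ at $x$ and depends continuously on $p$; for $\CP^n$, take the complement of the orthogonal hyperplane. Let $l_p$ be the affine map of $z$ whose leafwise $1$-jet at $x$ is $\sigma_p(x)$. Near $x$, the linear homotopy from $\sigma_p$ to the jet of $l_p$ consists of formal leafwise immersions, and it is holonomic for $p\in Q$. By the homotopy extension property of $(P,Q)$, a homotopy which stays holonomic over $Q$ and has a holonomic end can be replaced by one which is fixed over $Q$. Thus $Z_T$ is soft.

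Now let $T=[t_0,t_1]\times T'$ with $t_0<t_1$, and write $Z_J$ for $Z_{J\times T'}$. Fix a family $\sigma$ near $Z_T$. By induction there is a solution over each $Z_{\{t\}}$, and it is also a solution over $Z_J$ for some neighbourhood $J$ of $t$. By compactness, it suffices to show the following: if there are solutions $\tau^A$ over $Z_{[t_0,t]}$ and $\tau^B$ over $Z_{[t,t']}$, where $t_0<t<t'$, then there is a solution over $Z_{[t_0,t']}$.

Let $a_p$ and $b_p$ be the ends of $\tau^A$ and $\tau^B$. Since $Z_{\{t\}}$ is soft, (U) gives a holonomic homotopy $h_{p,s}$ from $b_p$ to $a_p$ such that $\tau^B*h$ is homotopic to $\tau^A$ near $Z_{\{t\}}$. For small $\epsilon>0$, these objects are defined near the respective sets
\[
A=Z_{[t_0,t+\epsilon]},\qquad B=Z_{[t-\epsilon,t']},\qquad C=A\cap B,
\]
and $(A,B)$ is a Cartan pair.

The family $h$ is a Runge problem for $C\subset B$. Solve it by Theorem \ref{th:Runge}, obtaining $\tilde h_{p,s}\in\Iscr(B)$. By Lemma \ref{lem:glue},
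\[
h_{p,s}\circ\alpha_{p,s}=\tilde h_{p,s}\circ\beta_{p,s}\quad\text{near }C,
\]
where $\alpha_{p,s}$ and $\beta_{p,s}$ are the identity if $s=0$ or $p\in Q$. Prolong $\tau^A$ by the holonomic homotopy $a_p\circ\alpha_{p,s}$, and prolong $\tau^B$ by $\tilde h_{p,s}\circ\beta_{p,s}$. The ends of the two new solutions agree near $C$.

Near $C$, the new solutions are homotopic with fixed ends. Indeed, the square $(s,s')\mapsto h_{p,s}\circ\alpha_{p,s'}$ deforms its diagonal into $h$ followed by $a_p\circ\alpha_{p,s'}$, and $\tau^B*h$ is homotopic to $\tau^A$. Let $\tau_v$, $v\in[0,1]$, be such a homotopy from the solution over $A$ to the solution over $B$. Choose a continuous function $\chi:Z\to[0,1]$ equal to $0$ near $\overline{A\setminus B}$ and to $1$ near $\overline{B\setminus A}$. Using $\tau_{\chi(x)}$ at points $x$ near $C$, and the two new solutions elsewhere, we obtain a solution over $A\cup B$.
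\end{proof}

\begin{proof}[Proof of Theorem \ref{th:PHP}]
Exhaust $Z$ by compact $\Oscr(Z)$-convex sets $K_0\subset K_1\subset\cdots$, each contained in the interior of the next, such that $K\subset\mathring K_0$ and $\sigma^{(0)}=\sigma$ is holonomic near $K_0$.

Suppose that $\sigma^{(j)}$ is a family on $Z$ which equals $\sigma$ for $p\in Q$ and is given near $K_j$ by a holonomic family $f$. By Lemma \ref{lem:soft}, it has a solution $\tau$ over $K_{j+1}$, ending at some family $b$. Over $K_j$, the constant homotopy is another solution. By (U), there is a holonomic homotopy $h$ from $b$ to $f$ near $K_j$ such that $\tau*h$ is homotopic there to the constant homotopy, with fixed ends.

The family $h$ is a Runge problem for $K_j\subset K_{j+1}$. Solve it by Theorem \ref{th:Runge}, obtaining $\tilde h$. Then $\tau*\tilde h$ is a solution over $K_{j+1}$. Let $\mu$ be the linear homotopy near $K_j$ from $f$ to the end of $\tilde h$. It is holonomic and as small as we wish. Linear interpolation between $h$ and $\tilde h$ shows that $\tau*\tilde h$ is homotopic to $\mu$ near $K_j$, with fixed ends. Using a cut-off function in this last homotopy, we obtain a solution over $K_{j+1}$ which equals $\mu$ near $K_j$.

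Now multiply the time parameter by a cut-off function which equals $1$ near $K_{j+1}$ and is supported where this solution is defined. The result is a homotopy on $Z$ from $\sigma^{(j)}$ to a family $\sigma^{(j+1)}$ which is holonomic near $K_{j+1}$. On $K_j$, this homotopy is holonomic and arbitrarily small.

Run the $j$-th homotopy during the interval $[1-2^{-j},1-2^{-j-1}]$. If the sizes of the homotopies on the sets $K_j$ decrease fast enough, the concatenation extends continuously to $t=1$, its end is holonomic with invertible leafwise differential, and it stays as close as desired to $\sigma$ on $K_0$. This is the required homotopy.
\end{proof}

\end{document}
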